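\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\rd{\mathrm{d}}
\def\ri{\mathrm{i}}
\def\tr{\mathop{\mathrm{tr}}\nolimits}
\def\Lip{\mathop{\mathrm{Lip}}\nolimits}
\def\dG{\rd\Gamma}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cL{\mathcal{L}}
\def\gF{\mathfrak{F}}
\newcommand{\wick}[2]{{:}#1{:}_{#2}}

\begin{document}
\title{The Fermi surface of weakly interacting lattice fermions\\
  to all orders in the coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We show that the ground states of the Hubbard model, and of other
  lattice fermions with finite range interaction, have a Fermi surface
  to all orders in the coupling $U$. This holds in every dimension,
  provided the free Fermi surface contains no critical point. For each
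  $n$ and small $U$ there is a Fermi sea $F$ such that the momentum
  distribution obeys
  $$|\gamma(p)-1_F(p)|\leq|U|^{2-\epsilon}$$
  outside a set of relative size $|U|^n$, uniformly in the volume.
  Luttinger's theorem holds to the same precision.
\end{abstract}

\section{Introduction}

\subsection{Lattice fermions}

Let $\Lambda:=(\mathbb Z/L\mathbb Z)^d$ with $d\geq1$, let $h:=2\pi/L$,
and let $\Lambda^*:=h\Lambda\subset\mathbb T^d$ be the set of momenta.
On the fermionic Fock space over $\ell^2(\Lambda)\otimes\mathbb C^2$ we
write $c_{x\sigma}$ and $c_{p\sigma}$ for the annihilation operators in
position and momentum space, and
$\dG(\xi):=\sum_{p,\sigma}\xi(p)c^*_{p\sigma}c_{p\sigma}$. The
Hamiltonian is
\begin{equation}
  \label{eq:H}
  H:=\dG(\xi_0)+\frac U2\sum_{x,z,\sigma,\tau}v(z)\,
  c^*_{x\sigma}c^*_{x+z,\tau}c_{x+z,\tau}c_{x\sigma}.
\end{equation}
Here $v$ is a real even function of finite support, and $U$ may have
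either sign. The dispersion $\xi_0\in C^\infty(\mathbb T^d)$ is real and
includes the chemical potential. We assume that the free Fermi surface
$\{\xi_0=0\}$ is not empty and that $\nabla\xi_0\neq0$ on it. We put
$$\nu:=(2\pi)^{-d}\int_{\xi_0=0}\frac{\rd S}{|\nabla\xi_0|}.$$
The Hubbard model is the case $v=\delta_0$,
$\xi_0(p)=-2\sum_j\cos p_j-\mu$. In three dimensions our assumption
admits all $|\mu|<6$ with $|\mu|\neq2$, including half filling.

We denote the lowest eigenvalue of $H$ by $E_0$ and the number of
particles of spin $\sigma$ by $N_\sigma$. The free energy per site is
$\varphi(T):=-T|\Lambda|^{-1}\log\tr e^{-H/T}$, with
$\varphi(0):=E_0/|\Lambda|$.

\subsection{The one-particle density matrix}

The diagonal of the one-particle density matrix $\gamma$ of a state,
$\gamma_\sigma(p):=\langle c^*_{p\sigma}c_{p\sigma}\rangle$, is its
momentum distribution. For $U=0$ the ground state has
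$\gamma_\sigma=1_{\{\xi_0<0\}}$ off the Fermi surface. Migdal
\cite{Migdal} and Luttinger \cite{Luttinger} argued that the interaction
moves this discontinuity and lowers it, but does not destroy it.
Luttinger added that the volume enclosed by the new surface is still
given by the particle density. These two assertions are basic to the
theory of metals. Their derivation assumes that perturbation theory
describes the ground state to all orders.

They are not expected to be exactly true. In one dimension the
discontinuity is absent (Benfatto et al.\ \cite{BGPS}). In higher
dimensions pairing should round it off on a scale smaller than any power
of $U$ (Kohn and Luttinger \cite{KL}). The natural question is therefore
whether they hold for the true ground state up to errors smaller than any
power of $U$.

The individual terms of the perturbation series were controlled by
Feldman and Trubowitz \cite{FT} and by Feldman, Salmhofer, and Trubowitz
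\cite{FST}. In two dimensions, and under geometric conditions on the
Fermi curve, the series is known to converge down to exponentially small
temperatures (Disertori and Rivasseau \cite{DR}; Benfatto, Giuliani, and
Mastropietro \cite{BGM}). For asymmetric curves it converges at zero
temperature (Feldman, Kn\"orrer, and Trubowitz \cite{FKT}). The sector
counting behind these results is two-dimensional. In three dimensions a
single scale has been treated (Magnen and Rivasseau \cite{MR}), and so
have the contributions that need no renormalization (Disertori, Magnen,
and Rivasseau \cite{DMR}).

Variational methods work in every dimension. They have given the accuracy
of Hartree--Fock theory for the Hubbard model (Bach and Poelchau
\cite{BP}) and the correlation energy in the mean-field regime
(Christiansen, Hainzl, and Nam \cite{CHN}). They have also given an upper
bound on the correlation energy in the thermodynamic limit (Benedikter et
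al.\ \cite{BLPS}) and the momentum distribution of trial states
(Benedikter and Lill \cite{BL}). An energy estimate of fixed order,
however, says nothing about momenta within a certain fixed power of $U$
from the Fermi surface. To our knowledge the question above has remained
open for $d\geq3$. We answer it as follows.

\begin{theorem}
  \label{t1}
  Let $n\in\mathbb N$ and $0<\epsilon<1$. There is $U_0>0$ such that for
  $0<|U|\leq U_0$ and $L\geq|U|^{-4n-12}$ there is a real function
  $\xi_U$ on $\mathbb T^d$ with
  $\|\xi_U-\xi_0\|_{W^{1,\infty}}\leq|U|^{1-\epsilon}$ and the following
  properties. Put $F:=\{p\in\Lambda^*\,|\,\xi_U(p)<0\}$.
  \begin{enumerate}
  \item[(i)] In every ground state of $H$,
    $$|\gamma_\sigma(p)-1_F(p)|\leq|U|^{2-\epsilon}$$
    for all but at most $|U|^n|\Lambda|$ pairs $(p,\sigma)$.
  \item[(ii)] In every ground state of $H$, and for both spins,
    $\bigl|\langle N_\sigma\rangle-|F|\bigr|\leq|U|^n|\Lambda|$.
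  \item[(iii)] For $|U|^n\leq T\leq1$,
    $$\varphi(T)-\varphi(0)=-\frac{\pi^2}3\,\nu\,T^2
    \bigl(1+O(|U|^{1-\epsilon}+T)\bigr).$$
  \end{enumerate}
  Both $U_0$ and the implied constant depend only on $\xi_0$, $v$, $n$,
  and $\epsilon$.
\end{theorem}

The set $\{\xi_U=0\}$ is a Lipschitz graph over the free Fermi surface.
Consider the two layers of thickness $|U|^{n/2}$ on either side of it. The
exceptional momenta in (i) form a fraction $O(|U|^{n/2})$ of each. So the
momentum distribution drops by $1-O(|U|^{2-\epsilon})$ over a distance
smaller than any prescribed power of $U$. Part (ii) is Luttinger's
theorem, and (iii) is the integrated form of the linear specific heat. The
set $F$ may depend on $L$ and $n$, but (i) determines it up to
$2|U|^n|\Lambda|$ points.

No curvature, symmetry, or absence of nesting is required of the Fermi
surface. Parts (i) and (ii) hold for every state whose energy is at most
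$E_0+|U|^{2n+6}|\Lambda|$. Part (ii) also shows that the total spin per
site of a ground state vanishes to all orders in $U$.

The theorem does not reach the exponentially small scales of
\cite{DR,BGM,FKT}. Where those two-dimensional results apply, they are
finer than ours. We also do not treat Fermi surfaces through a van Hove
point.

The proof starts from the idea that Siedentop \cite{Siedentop} used for
the M\"uller functional, following Bach \cite{Bach} and Graf and Solovej
\cite{GS}. Error terms are bounded by the deviation of $\gamma$ from a
projection. That deviation is dominated by the number of particles which
have evaporated from a reference Fermi sea. This number is small, because
evaporation costs energy except in a thin shell at the Fermi level. Used
once, the idea gives a fixed power of $U$. We use it shell by shell. Each
error is charged to the evaporation from its own shell, and the reference
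state is improved before the next shell is treated.

The improvement is a sequence of Schrieffer--Wolff transformations
\cite{SW}, ordered by energy as in G\l azek and Wilson \cite{GW} and
Wegner \cite{Wegner}. The power counting is that of \cite{FT}, and Wick
ordering at a running scale is taken from Salmhofer \cite{Salmhofer}. The
main new ingredient is Lemma \ref{l2}. It shows that this power counting
bounds the \emph{operator norm} of every graph, in every dimension. Its
proof combines a trace inequality of Agmon--H\"ormander type \cite{AH}
with the estimate of odd operators by anticommutators, which is due to
Bell \cite{Bell} (see also Christiansen \cite{Christiansen}). Since only
finitely many orders and shells occur, no series has to be summed.

\section{Simple bounds on graphs}
\label{sec:graphs}

We fix $n$ and $\epsilon$ and set
$$M:=2n+6,\qquad\theta:=|U|^{\epsilon/20}.$$
Thus $|U|\leq\theta^{20}$ and $L\geq|U|^{-2M}$. Constants $C$ depend on
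$\xi_0,v,n,\epsilon$, but not on $U$ or $L$. We always take $|U|$
sufficiently small.

For a function $m$ on $\Lambda^*$ let $D_jm(p):=(m(p+he_j)-m(p))/h$ and
$$\Lip m:=\max_j\|D_jm\|_\infty,\qquad
|m|_r:=\|m\|_\infty+\theta^3r\Lip m.$$
The norm $|\cdot|_r$ is submultiplicative and increases with $r$.

Choose $r_0,c_0>0$ and finitely many cubes covering
$\{|\xi_0|\leq2r_0\}$, such that on each cube one partial derivative of
$\xi_0$ has modulus at least $2c_0$. A real function $\xi$ on $\Lambda^*$
is \emph{admissible} if $\|\xi-\xi_0\|_\infty\leq r_0$ and
$\Lip(\xi-\xi_0)\leq c_0$. A \emph{shell of width} $r\geq h$ is a set
$\{|\xi|\leq r\}$ with admissible $\xi$.

Let $g$ be a function on $\Lambda$ with values in a Hilbert space, and let
$\hat g$ be its unitary Fourier transform. We put
$$[g]^2:=\|g\|\,\|\langle y\rangle g\|,\qquad
\langle y\rangle^2:=1+h^{-2}\sum_j|e^{\ri hy_j}-1|^2,$$
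with $\ell^2$ norms. Then
$\|\langle y\rangle g\|^2=\|\hat g\|^2+\sum_j\|D_j\hat g\|^2$. Note that
$[g]$ depends only on the numbers $\|g(y)\|$, is monotone in them, and is
invariant under $y\mapsto-y$.

\begin{lemma}
  \label{l1}
  Let $m$ be supported in a shell of width $r$, and define $g_m$ by
  $\hat g_m=m\hat g$. Then
  \begin{equation}
    \label{eq:trace}
    \|g_m\|\leq Cr^{1/2}\|m\|_\infty[g],\qquad
    [g_m]\leq C\theta^{-3}|m|_r[g].
  \end{equation}
  A shell of width $r$ has at most $Cr|\Lambda|$ points.
\end{lemma}
\begin{proof}
  For $r\geq r_0$ the first inequality follows from $\|g\|\leq[g]$. Let
  $r<r_0$, and consider one of the cubes with its distinguished direction
  $j$. In that direction $\xi$ is monotone with slope at least $c_0$.
  Hence a lattice line in direction $j$ meets the shell inside the cube in
  at most $Cr/h$ points. The restriction $u$ of $\hat g$ to the line obeys
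  $$\max_p\|u(p)\|^2\leq L^{-1}\|u\|^2+2h\|u\|\,\|D_ju\|.$$
  We sum over lines and cubes and use the Schwarz inequality. This proves
  the first bound. The choice $g=\delta_0$ gives the number of points.

  Next, $D_j(m\hat g)=m(\cdot+he_j)D_j\hat g+(D_jm)\hat g$. The function
  $D_jm$ is supported in the union of the shell and a translate of it. The
  first bound holds for the translate too, since multiplying $g$ by a
  phase does not change $[g]$. Therefore
  $$\|\langle y\rangle g_m\|\leq C\|m\|_\infty\|\langle y\rangle g\|
  +Cr^{1/2}(\Lip m)[g].$$
  Multiply by $\|g_m\|$. In the first term use
  $\|g_m\|\leq\|m\|_\infty\|g\|$, and in the second use the first bound.
  This gives $[g_m]\leq C(\|m\|_\infty+r\Lip m)[g]$.
\end{proof}

A \emph{symbol} is a polynomial $W$ in Grassmann variables
$\bar\psi_{p\sigma},\psi_{p\sigma}$. Given $f:\Lambda^*\to[0,1]$, let
$\wick Wf$ be the corresponding operator, Wick ordered with respect to the
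gauge invariant quasi-free state with occupation numbers $f(p)$. The
graded commutator of $\wick Wf$ with $c_{p\sigma}$ or $c^*_{p\sigma}$ is
the Wick ordered derivative of $W$ with respect to $\bar\psi_{p\sigma}$ or
$\psi_{p\sigma}$.

Fix an admissible $\xi$ and a scale $R\geq h$. A \emph{graph} $G$ consists
of the following data.
\begin{itemize}
\item A connected multigraph with four half-lines at each vertex, and a
  spanning tree $\cT$. Lines may join a vertex to itself. The unpaired
  half-lines are called \emph{legs}, and their number is $2k\geq0$.
\item For each line $\ell$ an orientation, a width $r_\ell\geq R$, and a
  function $m_\ell$ supported in some shell of width $r_\ell$. We put
  $C_\ell(x):=|\Lambda|^{-1}\sum_pm_\ell(p)e^{\ri px}$.
\item For each leg $\alpha$ a function $m_\alpha$ supported in
  $\{|\xi|\leq R\}$, a spin $\sigma$, and one of the two fields
  $$\phi^\alpha_x=|\Lambda|^{-1/2}\sum_pm_\alpha(p)e^{\ri px}\psi_{p\sigma},
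  \qquad
  \phi^\alpha_x=|\Lambda|^{-1/2}\sum_pm_\alpha(p)e^{-\ri px}\bar\psi_{p\sigma}.$$
  There are $k$ legs of each kind.
\end{itemize}
The symbol of the graph, again denoted by $G$, and its \emph{weight} are
\begin{gather}
  \label{eq:symbol}
  G:=\sum\ \prod_\ell C_\ell(x_\ell-x'_\ell)\prod_\alpha\phi^\alpha_{x_\alpha},\\
  \label{eq:weight}
  \|G\|_R:=R^{k-2}\prod_\alpha|m_\alpha|_R
  \prod_{\ell\in\cT}\theta^{-3}|m_\ell|_{r_\ell}
  \prod_{\ell\notin\cT}r_\ell|m_\ell|_{r_\ell}.
\end{gather}
The sum runs over the positions of all vertices. The points
$x_\ell,x'_\ell$ are the positions of the two ends of $\ell$, and
$x_\alpha$ is the position of the vertex carrying $\alpha$.

We write $\|W\|_R\leq a$ if $W=\int G_t\,\rd\mu(t)$ for a complex measure
$\mu$ with $\int\|G_t\|_R\,\rd|\mu|(t)\leq a$. In this section constants
may also depend on the number of vertices. In Section \ref{sec:shell} that
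number is bounded in terms of $n$ and $\epsilon$.

\begin{lemma}
  \label{l2}
  Let $G$ be a graph and $0\leq f\leq1$.
  \begin{enumerate}
  \item[(a)] $\|\wick Gf\|\leq C|\Lambda|R^2\|G\|_R$.
  \item[(b)] $\|[c_{p\sigma},\wick Gf]\|\leq CR\|G\|_R$, and likewise for
    $c^*_{p\sigma}$.
  \item[(c)] The matrix of operators
    $(\wick{\partial_i\partial_jG}f)_{i,j}$, where $i$ and $j$ run over
    the Grassmann variables, has norm at most $CR\|G\|_R$.
  \item[(d)] If $k=1$, then
    $G=\sum_p\Sigma(p)\bar\psi_{p\sigma}\psi_{p\tau}$ with
    $|\Sigma|_R\leq CR\|G\|_R$.
  \end{enumerate}
  In (a)--(c) one may replace $|m_\alpha|_R$ by $\|m_\alpha\|_\infty$ in
  the weight.
\end{lemma}
\begin{proof}
  We begin with (d). In momentum space each line $\ell\notin\cT$ carries
  an independent momentum, summed with the factor $|\Lambda|^{-1}$. By
  Lemma \ref{l1} this sum contributes at most
  $Cr_\ell\|m_\ell\|_\infty$. The variable $p$ enters only the legs and
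  the tree lines, with coefficient $0$ or $\pm1$. We bound those factors
  by their suprema. A difference quotient in $p$ falls on one of them and
  costs at most $(\theta^3R)^{-1}$, because $r_\ell\geq R$. This proves
  (d).

  \emph{Reduction to trees.} Cut each line $\ell\notin\cT$ in two. Attach
  to one half an annihilation field with function $m_\ell$. Attach to the
  other half a creation field whose function is the indicator of the
  support of $m_\ell$. We call these halves and the legs \emph{leaves}.
  Each leaf $\alpha$ has a width $r_\alpha\geq R$, namely $r_\ell$ or $R$.
  Give every leaf its own species of fermions. Let $\tilde G$ be the
  operator \eqref{eq:symbol} formed with the tree lines and the fields of
  all leaves, and let $\gF$ be the Fock space of all species. Fields of
  different leaves anticommute, so their order affects only the overall
  sign.

  We recover $\wick Gf$ from $\tilde G$ by partial expectations. Let
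  $c,c'$ be the two species of a cut line. Take the expectation in the
  state in which all modes $(c+c')/\sqrt2$ are full and all modes
  $(c-c')/\sqrt2$ are empty. This produces $\pm\frac12C_\ell$. For the
  species $c^1,\dots,c^q$ of the legs write
  $c^\alpha=\sum_\beta O_{\alpha\beta}b^\beta$, where $O$ is orthogonal
  and $O_{\alpha1}=q^{-1/2}$. Identify $b^1$ with the original fermions,
  and take the expectation over $b^2,\dots,b^q$ in the quasi-free state
  with occupation $f$. A product of fields of different species is already
  Wick ordered with respect to the occupation $f$ in all species, and $O$
  preserves this ordering. The partial expectation therefore sets
  $b^2,\dots,b^q$ to zero and leaves
  $q^{-q/2}\wick{\prod_\alpha\phi^\alpha}f$.

  The same holds when one or two legs have been removed by
  differentiation. Partial expectations in even states are unital and
  completely positive, hence contractive on matrices of operators. It is
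  therefore enough to prove (a)--(c) for $\tilde G$.

  \emph{Branches.} A branch is a family $(X_x)_{x\in\Lambda}$ which is
  either the field of a leaf or of the form
  $$X_x=\sum_yC_\ell(\pm(x-y))X^1_yX^2_yX^3_y,$$
  where $X^1,X^2,X^3$ are branches with disjoint sets of leaves. A branch
  has an odd number of leaves. Put
  $$\omega(X):=\prod_{\text{lines of }X}\theta^{-3}|m_\ell|_{r_\ell}
  \prod_{\text{leaves of }X}r_\alpha^{1/2}\|m_\alpha\|_\infty.$$
  Write the field of a leaf as
  $\phi^\alpha_x=\sum_pu^\alpha_x(p)\,b^\alpha_p$, where $b^\alpha_p$ now
  stands for a creation or an annihilation operator. For a set $J$ of
  leaves, let $X^J_x$ arise from $X_x$ by replacing $\phi^\alpha_y$ with
  the vector $u^\alpha_y\in\ell^2(\Lambda^*)$ for every $\alpha\in J$. It
  maps $\gF$ to $\ell^2(\Lambda^*)^{\otimes J}\otimes\gF$. We claim that
  \begin{equation}
    \label{eq:branch}
    \|X^J_x\|\leq C\omega(X)\qquad\text{for all $x$ and all $J$.}
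  \end{equation}

  The case $J=\emptyset$ follows from the others. Indeed, let
  $A=\sum w(p_1,\dots,p_q)\,b^1_{p_1}\cdots b^q_{p_q}$ be multilinear in
  an odd number $q$ of species. Then
  $$AA^*=\sum w(p)\overline{w(p')}\prod_\alpha
  \bigl(\delta_{p_\alpha p'_\alpha}-b^{\alpha*}_{p'_\alpha}b^\alpha_{p_\alpha}\bigr)
  =\sum_J(-1)^{q-|J|}(A^J)^*A^J.$$
  The term $J=\emptyset$ equals $-A^*A$. Hence
  \begin{equation}
    \label{eq:bell}
    \|A\|^2\leq\|A^*A+AA^*\|\leq\sum_{J\neq\emptyset}\|A^J\|^2.
  \end{equation}

  We prove \eqref{eq:branch} by induction on the number of vertices. For a
  single leaf it follows from the last assertion of Lemma \ref{l1}. In
  general we may assume $x=0$ and pick $\alpha\in J$. Follow the path from
  the root of the branch to $\alpha$. Each vertex on it carries two side
  branches, to which the induction hypothesis applies.

  Up to a sign, $X^J_0\Psi$ is computed as follows. Start with the
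  vector-valued function $g(y)=\delta_0(y)\Psi$, for which $[g]=\|\Psi\|$.
  At each line of the path, convolve $g$ with $C_\ell(\pm\,\cdot)$. At
  each vertex, apply the two side branches at the point $y$ to $g(y)$.
  Finally form $\sum_yu^\alpha_y\otimes g(y)$.

  By \eqref{eq:trace}, a line multiplies $[g]$ by at most
  $C\theta^{-3}|m_\ell|_{r_\ell}$. By induction, a vertex multiplies $[g]$
  by at most $C$ times the product of the two values of $\omega$. The
  final vector has norm $\|m_\alpha(\pm\,\cdot)\hat g\|$, which is at most
  $Cr_\alpha^{1/2}\|m_\alpha\|_\infty[g]$ by \eqref{eq:trace}. This proves
  \eqref{eq:branch}.

  \emph{Conclusion.} Choosing a vertex, we write
  $\tilde G=\pm\sum_xX^1_xX^2_xX^3_xX^4_x$. Since
  $\prod_i\omega(X^i)\leq R^2\|G\|_R$, we obtain (a).

  The commutator in (b) is a sum, over legs $\alpha$, of operators
  $\sum_yg(y)X^1_yX^2_yX^3_y$ with $\|g\|\leq\|m_\alpha\|_\infty$. Apply
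  \eqref{eq:bell}, and follow the path to a leaf $\beta\in J$ as before,
  now with $\|g\|$ in place of $[g]$. Lines on the path and the last leaf
  are bounded by the suprema of their functions. Compared with
  $R^2\|G\|_R$, we lose the factors $r_\alpha^{1/2}$ and $r_\beta^{1/2}$.
  Their product is at least $R$, which gives (b).

  The matrix in (c) is a sum over pairs of legs. For each pair follow the
  path between them. The corresponding matrix is a product of three kinds
  of operators on $\ell^2\otimes\gF$. These are the two matrices
  $(u^\alpha_x(p))$, the convolutions with the $C_\ell$ on the path, and
  the side branches, which are diagonal in $x$. The first two kinds are
  bounded by the suprema of their functions, and the third by
  \eqref{eq:branch}. Again two factors $R^{1/2}$ are lost.
\end{proof}

The \emph{transfer} of a monomial
$\prod_i\bar\psi_{p_i\sigma_i}\prod_j\psi_{q_j\tau_j}$ is
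$\Delta:=\sum_i\xi(p_i)-\sum_j\xi(q_j)$. We say that $W$ has transfer at
most $a$ if $|\Delta|\leq a$ for each of its monomials. Functions of
$\Delta$ act on symbols monomial by monomial, and
$$[\dG(\xi),\wick Wf]=\wick{\Delta W}f.$$
For a real function $b$ on $\Lambda^*$, let $\Gamma(b)W$ arise from $W$ by
multiplying every variable of momentum $p$ by $b(p)$. Let $[W,W']_f$ be
the symbol of $[\wick Wf,\wick{W'}f]$.

\begin{lemma}
  \label{l3}
  Let $f,f'$ take values in $[0,1]$, let $|f|_R,|f'|_R,|b|_R\leq C$, and
  put $\lambda:=\theta^3R$.
  \begin{enumerate}
  \item[(a)] $\|[W,W']_f\|_R\leq C\theta^{-3}R\,\|W\|_R\|W'\|_R$. Bounds
    on the transfers add.
  \item[(b)] $\wick Wf=\wick{W'}{f'}$ for a symbol $W'$ with
    $\|W'\|_R\leq C\|W\|_R$ and no larger transfer.
  \item[(c)] $\|\Gamma(b)W\|_R\leq C\|W\|_R$.
  \item[(d)] If $g\in L^2(\mathbb R)$ is smooth and all its derivatives of
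    positive order are integrable, then
    $\|g(\Delta/\lambda)W\|_R\leq C_g\|W\|_R$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (a) By Wick's theorem, the commutator of two graphs is a sum of graphs
  in which $s\geq1$ legs of the one are joined to legs of the other. The
  terms with $s=0$ cancel. A new line carries $m_\alpha m_{\alpha'}f$ or
  $m_\alpha m_{\alpha'}(1-f)$, and we give it the width $R$. One new line
  is added to the union of the two trees. The new weight is at most $C$
  times the product of the old weights times
  $$R^{k+k'-s-2}\cdot\theta^{-3}R^{s-1}\cdot R^{4-k-k'}=\theta^{-3}R.$$
  A contraction deletes a pair $\bar\psi_{p\sigma},\psi_{p\sigma}$, which
  does not change $\Delta$.

  (b) A change of ordering joins pairs of legs of one graph by lines
  carrying $\pm m_\alpha m_{\alpha'}(f'-f)$. Each such line lowers $k$ by
  one and contributes its width $R$. So the weight grows at most by a
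  constant.

  Part (c) follows from submultiplicativity. For (d) write
  $g(s)=\int\tilde g(t)e^{\ri ts}\rd t$. By assumption, all moments of
  $|\tilde g|$ are finite. The operator $e^{\ri t\Delta/\lambda}$
  multiplies each leg by $e^{\pm\ri t\xi/\lambda}$, and
  $|e^{\pm\ri t\xi/\lambda}|_R\leq1+C|t|$.
\end{proof}

\section{Bound on the Hamiltonian: removal of shells}
\label{sec:shell}

Given $\xi$, set $a_{p\sigma}:=c_{p\sigma}$ if $\xi(p)\geq0$ and
$a_{p\sigma}:=c^*_{p\sigma}$ otherwise. Then $a^*_{p\sigma}a_{p\sigma}$
counts a particle outside the Fermi sea or a hole inside it.

We call a triple $(\xi,f,W)$ \emph{regular at scale} $R$ if the following
conditions hold.
\begin{enumerate}
\item[(R1)] $\xi$ is real and
  $\|\xi-\xi_0\|_\infty+\Lip(\xi-\xi_0)\leq C\theta^{-3}|U|$. In
  particular $\xi$ is admissible.
\item[(R2)] $0\leq f\leq1$, $|f|_R\leq C$, and $f=1_{\{\xi<0\}}$ wherever
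  $|\xi|\geq2\theta^2R$.
\item[(R3)] $\|W\|_R\leq C|U|$, all graphs of $W$ have at least four legs,
  and $W$ has transfer at most $\theta^2R$.
\item[(R4)] $\wick Wf$ is self-adjoint and invariant under spin rotations.
\end{enumerate}
In the next lemma, the constants and the number of vertices in the
conclusion depend only on those in the hypothesis and on
$\xi_0,n,\epsilon$.

\begin{lemma}
  \label{l4}
  Let $(\xi,f,W)$ be regular at a scale $R\in[|U|^M,\theta^{-3}]$. Then
  there are a triple $(\xi',f',W')$ regular at scale $\theta R$, a unitary
  $\cV$, a number $E'$, and a self-adjoint operator $B$ such that
  $$\bigl\|\cV^*(\dG(\xi)+\wick Wf)\cV-E'-\dG(\xi')-\wick{W'}{f'}-B\bigr\|
  \leq C|U|^M|\Lambda|.$$
  Moreover $|\xi'-\xi|_R\leq C|U|R$ and
  \begin{equation}
    \label{eq:B}
    \pm B\leq C|U|R\,\cN,\qquad
    \cN:=\sum_\sigma\ \sum_{|\xi(p)|\geq\theta^{3/2}R}a^*_{p\sigma}a_{p\sigma}.
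  \end{equation}
  The unitary commutes with $N_\uparrow$, $N_\downarrow$, and all
  $c_{p\sigma}$ with $|\xi(p)|\geq2\theta R$. For every $p$,
  $$\|\cV^*c_{p\sigma}\cV-c_{p\sigma}\|\leq C\theta^{-3}|U|.$$
\end{lemma}
\begin{proof}
  Fix a smooth even $\chi:\mathbb R\to[0,1]$ with $\chi(s)=1$ for
  $|s|\leq1$ and $\chi(s)=0$ for $|s|\geq2$. Put $\lambda:=\theta^3R$ and
  $$\chi_1:=\chi\Bigl(\frac\xi{\theta R}\Bigr),\qquad
  \chi_2:=\chi\Bigl(\frac{4\xi}{\theta R}\Bigr),\qquad
  \Pi:=\bigl(1-\chi(4\Delta/\lambda)\bigr)\Gamma(\chi_1).$$
  All operations below commute with spin rotations and preserve
  self-adjointness.

  \emph{Lowering the transfer.} Let $K:=2M$, $Z_0:=0$, and $Y_0:=W$. For
  $0\leq i<K$ define
  \begin{gather*}
    S_i:=-\Delta^{-1}\Pi Y_i,\qquad\cL_iP:=[P,S_i]_f,\qquad
    Z_{i+1}:=Z_i+(1-\Pi)Y_i,\\
    Y_{i+1}:=\sum_{s=1}^K\frac1{s!}\,\cL_i^s
    \Bigl(Z_i+Y_i-\frac{\Pi Y_i}{s+1}\Bigr).
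  \end{gather*}
  Lemma \ref{l3}, applied with $g(s)=\chi(4s)$ and
  $g(s)=(1-\chi(4s))/s$, shows that $\Pi$ is bounded for $\|\cdot\|_R$ and
  that
  $$\|S_i\|_R\leq C\lambda^{-1}\|Y_i\|_R,\qquad
  \|\cL_iP\|_R\leq C\theta^{-6}\|Y_i\|_R\|P\|_R.$$
  Since $\theta^{-6}|U|\leq|U|^{1/2}$, induction gives
  $\|Y_i\|_R\leq C|U|^{1+i/2}$ and $\|Z_i\|_R\leq C|U|$. The number of
  commutators is bounded. Hence all these symbols have transfer at most
  $C\theta^2R$.

  The adjoint reverses the sign of $\Delta$, so $\wick{S_i}f$ is
  anti-self-adjoint. Put $\cV_i:=\exp\wick{S_i}f$. We have
  $[\dG(\xi),\wick{S_i}f]=-\wick{\Pi Y_i}f$. Taylor's formula therefore
  gives
  $$\cV_i^*\bigl(\dG(\xi)+\wick{Z_i+Y_i}f\bigr)\cV_i
  =\dG(\xi)+\wick{Z_{i+1}+Y_{i+1}}f+\mathrm{Rem}_i,$$
  where
  $$\|\mathrm{Rem}_i\|\leq\|\wick{\cL_i^{K+1}(Z_i+Y_i)}f\|
  +\|\wick{\cL_i^{K+1}\Pi Y_i}f\|.$$
  By Lemma \ref{l2}(a) and $R^2|U|\leq1$, this is at most
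  $C|U|^M|\Lambda|$. The same bound holds for $\wick{Y_K}f$. With
  $\cV:=\cV_0\cdots\cV_{K-1}$ and $Z:=Z_K$ we obtain
  $$\bigl\|\cV^*(\dG(\xi)+\wick Wf)\cV-\dG(\xi)-\wick Zf\bigr\|
  \leq C|U|^M|\Lambda|.$$

  Each $\wick{S_i}f$ is even, conserves $N_\uparrow$ and $N_\downarrow$,
  and involves only modes with $|\xi|<2\theta R$. By Lemma \ref{l2}(b),
  its commutator with $c_{p\sigma}$ has norm at most $C|U|R/\lambda$. This
  proves the assertions on $\cV$.

  \emph{The outer part.} Let $Q:=Z-\Gamma(\chi_2)Z$ and $B:=\wick Qf$.
  Call a variable \emph{raising} if it corresponds to some
  $a^*_{p\sigma}$, and \emph{lowering} otherwise. The transfer of a
  monomial is the sum of $|\xi|$ over its raising variables minus the sum
  over its lowering variables.

  Every monomial of $Q$ contains a variable with $|\xi|\geq\theta R/4$.
  Its transfer is at most $C\theta^2R$, and its degree is bounded. So it
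  also contains a variable of the opposite kind with
  $|\xi|\geq\theta R/C$. Both momenta lie in
  $A:=\{|\xi|\geq\theta^{3/2}R\}$. Therefore
  $Q=\sum_{s,t\geq1}Q_{st}$, where the monomials of $Q_{st}$ have $s$
  raising and $t$ lowering variables with momenta in $A$.

  By (R2), Wick ordering is normal ordering in the $a_{p\sigma}$ for
  $p\in A$. Euler's identity thus gives
  $$\wick{Q_{st}}f=\pm\frac1{st}\sum_{i,j}a_i^*\,
  \wick{\partial_i\partial_jQ_{st}}f\,a_j.$$
  Here $i,j$ run over $A\times\{\uparrow,\downarrow\}$, and the
  derivatives refer to the variables of $a^*_i$ and $a_j$. The graphs of
  $Q_{st}$ arise from those of $Q$ by multiplying the legs with indicator
  functions. Lemma \ref{l2}(c) and the last sentence of that lemma now
  yield \eqref{eq:B}.

  \emph{The inner part.} Since $\chi_1\chi_2=\chi_2$, we have
  $\Gamma(\chi_2)(1-\Pi)=\chi(4\Delta/\lambda)\Gamma(\chi_2)$. Hence
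  $\Gamma(\chi_2)Z$ has transfer at most $\lambda/2$. Its legs are
  supported in $\{|\xi|\leq\theta R/2\}$.

  Let $f'$ be a fixed smooth function of $\xi/\lambda$ with values in
  $[0,1]$, equal to $1$ for $\xi\leq-\lambda$ and to $0$ for
  $\xi\geq\lambda$. Then $|f'|_R\leq C$. Reorder with respect to $f'$ by
  Lemma \ref{l3}(b), and sort the graphs by the number of legs. This gives
  $$\wick{\Gamma(\chi_2)Z}f=E'+\dG(\Sigma)+\wick{W'}{f'},$$
  where $W'$ collects the graphs with at least four legs. By symmetry,
  $\Sigma$ is real and independent of the spin. By Lemma \ref{l2}(d),
  $|\Sigma|_R\leq C|U|R$. Put $\xi':=\xi+\Sigma$.

  It remains to check regularity at scale $\theta R$. Condition (R4) is
  clear. We have $\|\Sigma\|_\infty+\Lip\Sigma\leq C\theta^{-3}|U|$, which
  gives (R1). We also have $\|\Sigma\|_\infty\leq\theta^4R$, which gives
  (R2). For the same reason the legs of $W'$ are supported in
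  $\{|\xi'|\leq\theta R\}$, and its transfer with respect to $\xi'$ is at
  most $\lambda/2+C\theta^4R\leq\theta^3R$. Finally, for $k\geq2$ the
  weight \eqref{eq:weight} does not increase when $R$ is replaced by
  $\theta R$. This proves (R3).
\end{proof}

\begin{corollary}
  \label{c1}
  There are a real function $\xi_U$ on $\Lambda^*$, a number $E$, a
  unitary $\cU$ commuting with $N_\uparrow$ and $N_\downarrow$, and a
  number $\eta=C\theta^{-3}|U|$ such that
  \begin{gather}
    \label{eq:close}
    \|\xi_U-\xi_0\|_\infty+\Lip(\xi_U-\xi_0)\leq\eta,\qquad
    \|\cU^*c_{p\sigma}\cU-c_{p\sigma}\|\leq\eta,\\
    \label{eq:normal}
    \pm\bigl(\cU^*H\cU-E-H_U\bigr)\leq\eta H_U+C|U|^M|\Lambda|.
  \end{gather}
  Here $H_U:=\sum_{p,\sigma}|\xi_U(p)|\,a^*_{p\sigma}a_{p\sigma}$, with
  $a_{p\sigma}$ defined by $\xi_U$.
\end{corollary}
\begin{proof}
  Let $R_j:=\theta^{j-3}$. The interaction in \eqref{eq:H} is
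  $\wick{W_0}0$, where $W_0$ is a finite sum of graphs with one vertex,
  whose legs carry the functions $1$ or $e^{\pm\ri pz}$. The triple
  $(\xi_0,0,W_0)$ is regular at scale $R_0$, because
  $\theta^2R_0=\theta^{-1}$ exceeds $4\|\xi_0\|_\infty$.

  Apply Lemma \ref{l4} at the scales $R_0,\dots,R_{J-1}$, where $J$ is the
  first index with $R_J<|U|^M$. The number $J$ depends only on $n$ and
  $\epsilon$. Hence all constants, and the sizes of all graphs, are
  bounded independently of $U$ and $L$. Denote the objects at step $j$ by
  $\xi_j,f_j,W_j,\cV^{(j)},B_j,\cN_j$, and put
  $$\cU:=\cV^{(0)}\cdots\cV^{(J-1)},\qquad\xi_U:=\xi_J.$$
  Then \eqref{eq:close} holds, and $\|\xi_i-\xi_j\|_\infty\leq C|U|R_j$
  for $i>j$.

  For $i>j$ the unitary $\cV^{(i)}$ acts only on modes with
  $|\xi_i|<2\theta R_i$. These satisfy
  $|\xi_j|<3\theta^2R_j<\theta^{3/2}R_j$. So $\cV^{(i)}$ commutes with
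  $\cN_j$, and the bound \eqref{eq:B} on $B_j$ survives all later
  conjugations. On the modes counted by $\cN_j$, the function $\xi_U$ has
  the sign of $\xi_j$ and obeys $|\xi_U|\geq\theta^{3/2}R_j/2$. Hence
  $$|U|R_j\cN_j\leq2\theta^{-3/2}|U|\,H_U.$$
  Finally, $\|\wick{W_J}{f_J}\|\leq C|U|R_J^2|\Lambda|$ by Lemma
  \ref{l2}(a), and $\dG(\xi_U)-H_U$ is a constant. Adding the errors gives
  \eqref{eq:normal}.
\end{proof}

\section{Degree of evaporation of the dressed ground state}
\label{sec:evaporation}

Let $P$ be the one-particle projection onto $F=\{\xi_U<0\}$, for both
spins. For a state $\Phi$ with one-particle density matrix $\gamma_\Phi$
we use the degree of evaporation of \cite{Siedentop}, in a form that
counts both particles and holes:
$$\delta(\gamma_\Phi,P):=\tr\bigl[(1-P)\gamma_\Phi+P(1-\gamma_\Phi)\bigr]
=\sum_{p,\sigma}\|a_{p\sigma}\Phi\|^2.$$
It dominates $\tr[\gamma_\Phi(1-\gamma_\Phi)]$. The next lemma shows that
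it vanishes to the prescribed order once the ground state has been dressed
by $\cU$.

\begin{lemma}
  \label{l5}
  Let $\Psi$ be normalized with
  $\langle\Psi,H\Psi\rangle\leq E_0+|U|^M|\Lambda|$, and let
  $\Phi:=\cU^*\Psi$. Then
  $$\delta(\gamma_\Phi,P)\leq C|U|^{n+3}|\Lambda|.$$
\end{lemma}
\begin{proof}
  The lowest eigenvalue of $H_U$ is zero. So \eqref{eq:normal} gives
  $|E_0-E|\leq C|U|^M|\Lambda|$, and then
  $\langle\Phi,H_U\Phi\rangle\leq C|U|^M|\Lambda|$. For $s\geq h$ the
  Pauli principle and Lemma \ref{l1} yield
  $$\delta(\gamma_\Phi,P)\leq2\,\#\{|\xi_U|\leq s\}
  +s^{-1}\langle\Phi,H_U\Phi\rangle
  \leq C\bigl(s+s^{-1}|U|^M\bigr)|\Lambda|.$$
  Choose $s=|U|^{M/2}=|U|^{n+3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
  Extend $\xi_U-\xi_0$ from $\Lambda^*$ to $\mathbb T^d$ by multilinear
  interpolation. By \eqref{eq:close}, its $W^{1,\infty}$ norm is at most
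  $C\eta$. Since $\eta=C|U|^{1-3\epsilon/20}$, this is at most
  $|U|^{1-\epsilon}$ for small $U$. Let $\Psi$ and $\Phi$ be as in Lemma
  \ref{l5}.

  (i) By \eqref{eq:close},
  $$|\gamma_\sigma(p)-1_F(p)|=\|a_{p\sigma}\Psi\|^2
  \leq\bigl(\|a_{p\sigma}\Phi\|+\eta\bigr)^2.$$
  By Lemma \ref{l5}, $\|a_{p\sigma}\Phi\|>|U|$ holds for at most
  $C|U|^{n+1}|\Lambda|$ pairs $(p,\sigma)$. For all other pairs the right
  side is at most $(|U|+\eta)^2\leq|U|^{2-\epsilon}$.

  (ii) Since $\cU$ commutes with $N_\sigma$,
  $$\bigl|\langle\Psi,N_\sigma\Psi\rangle-|F|\bigr|
  =\bigl|\langle\Phi,N_\sigma\Phi\rangle-|F|\bigr|
  \leq\delta(\gamma_\Phi,P).$$

  (iii) Let $\kappa(s):=|\Lambda|^{-1}\#\{p\in\Lambda^*\,|\,|\xi_U(p)|\leq s\}$.
  By \eqref{eq:normal} and the min-max principle, $\varphi(T)-\varphi(0)$
  lies, up to $O(|U|^M)$, between the free energies per site of
  $(1-\eta)H_U$ and $(1+\eta)H_U$. The free energy per site of $bH_U$ is
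  \begin{equation}
    \label{eq:free}
    -\frac{2T}{|\Lambda|}\sum_p\log\bigl(1+e^{-b|\xi_U(p)|/T}\bigr)
    =-2b\int_0^\infty\frac{\kappa(s)\,\rd s}{1+e^{bs/T}}.
  \end{equation}
  Near the free Fermi surface use $t=\xi_0$ as a transversal coordinate.
  Then $\partial_t\xi_U=1+O(\eta)$ almost everywhere, and
  $|t|\leq s+C\eta$ on $\{|\xi_U|\leq s\}$. So this set has normalized
  measure $2\nu s(1+O(\eta+s))$. For $s$ bounded away from zero the same
  formula is trivially true. Comparing with the sets for $s\pm Ch$, we
  find
  $$\kappa(s)=2\nu s\bigl(1+O(\eta+s)\bigr)+O(h).$$
  For $b=1\pm\eta$, the expression \eqref{eq:free} therefore equals
  $$-\frac{\pi^2}3\,\nu\,T^2\bigl(1+O(\eta+T)\bigr)+O(hT).$$
  For $T\geq|U|^n$ both $hT$ and $|U|^M$ are at most $|U|T^2$. This
  completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} S.~Agmon and L.~H\"ormander. Asymptotic properties of
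  solutions of differential equations with simple characteristics.
  \emph{J. Analyse Math.} 30 (1976), 1--38.
\bibitem{Bach} V.~Bach. Error bound for the Hartree--Fock energy of atoms
  and molecules. \emph{Comm. Math. Phys.} 147 (1992), 527--548.
\bibitem{BP} V.~Bach and J.~Poelchau. Accuracy of the Hartree--Fock
  approximation for the Hubbard model. \emph{J. Math. Phys.} 38 (1997),
  2072--2083.
\bibitem{Bell} J.~S.~Bell. On a conjecture of C.~N.~Yang.
  \emph{Phys. Lett.} 2 (1962), 116.
\bibitem{BL} N.~Benedikter and S.~Lill. Momentum distribution of a Fermi
  gas in the random phase approximation. arXiv:2310.02706.
\bibitem{BLPS} N.~Benedikter, S.~Lill, M.~Porta, and B.~Schlein. Upper
  bound on the correlation energy of a dense Fermi gas in the
  thermodynamic limit. arXiv:2610.25262.
\bibitem{BGPS} G.~Benfatto, G.~Gallavotti, A.~Procacci, and B.~Scoppola.
  Beta function and Schwinger functions for a many fermions system in one
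  dimension. Anomaly of the Fermi surface. \emph{Comm. Math. Phys.} 160
  (1994), 93--171.
\bibitem{BGM} G.~Benfatto, A.~Giuliani, and V.~Mastropietro. Fermi liquid
  behavior in the 2D Hubbard model at low temperatures. \emph{Ann. Henri
    Poincar\'e} 7 (2006), 809--898.
\bibitem{Christiansen} M.~R.~Christiansen. Hilbert--Schmidt estimates for
  fermionic 2-body operators. arXiv:2305.00834.
\bibitem{CHN} M.~R.~Christiansen, C.~Hainzl, and P.~T.~Nam. The
  correlation energy of the electron gas in the mean-field regime.
  arXiv:2405.01386.
\bibitem{DMR} M.~Disertori, J.~Magnen, and V.~Rivasseau. Interacting Fermi
  liquid in three dimensions at finite temperature. Part I: Convergent
  contributions. \emph{Ann. Henri Poincar\'e} 2 (2001), 733--806.
\bibitem{DR} M.~Disertori and V.~Rivasseau. Interacting Fermi liquid in
  two dimensions at finite temperature, I and II. \emph{Comm. Math. Phys.}
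  215 (2000), 251--290 and 291--341.
\bibitem{FKT} J.~Feldman, H.~Kn\"orrer, and E.~Trubowitz. A two
  dimensional Fermi liquid. Part 1: Overview. \emph{Comm. Math. Phys.} 247
  (2004), 1--47.
\bibitem{FST} J.~Feldman, M.~Salmhofer, and E.~Trubowitz. Perturbation
  theory around nonnested Fermi surfaces I. \emph{J. Stat. Phys.} 84
  (1996), 1209--1336.
\bibitem{FT} J.~Feldman and E.~Trubowitz. Perturbation theory for many
  fermion systems. \emph{Helv. Phys. Acta} 63 (1990), 156--260.
\bibitem{GW} S.~D.~G\l azek and K.~G.~Wilson. Renormalization of
  Hamiltonians. \emph{Phys. Rev. D} 48 (1993), 5863--5872.
\bibitem{GS} G.~M.~Graf and J.~P.~Solovej. A correlation estimate with
  applications to quantum systems with Coulomb interactions. \emph{Rev.
    Math. Phys.} 6 (1994), 977--997.
\bibitem{KL} W.~Kohn and J.~M.~Luttinger. New mechanism for
  superconductivity. \emph{Phys. Rev. Lett.} 15 (1965), 524--526.
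\bibitem{Luttinger} J.~M.~Luttinger. Fermi surface and some simple
  equilibrium properties of a system of interacting fermions. \emph{Phys.
    Rev.} 119 (1960), 1153--1163.
\bibitem{MR} J.~Magnen and V.~Rivasseau. A single scale infinite volume
  expansion for three-dimensional many fermion Green's functions.
  \emph{Math. Phys. Electron. J.} 1 (1995).
\bibitem{Migdal} A.~B.~Migdal. The momentum distribution of interacting
  Fermi particles. \emph{Sov. Phys. JETP} 5 (1957), 333--334.
\bibitem{Salmhofer} M.~Salmhofer. Continuous renormalization for fermions
  and Fermi liquid theory. \emph{Comm. Math. Phys.} 194 (1998), 249--295.
\bibitem{SW} J.~R.~Schrieffer and P.~A.~Wolff. Relation between the
  Anderson and Kondo Hamiltonians. \emph{Phys. Rev.} 149 (1966), 491--492.
\bibitem{Siedentop} H.~Siedentop. Das asymptotische Verhalten der
  Grundzustandsenergie des M\"ullerfunktionals f\"ur schwere Atome.
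  arXiv:0811.2453.
\bibitem{Wegner} F.~Wegner. Flow-equations for Hamiltonians. \emph{Ann.
    Physik} 3 (1994), 77--91.
\end{thebibliography}

\end{document}
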